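\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\begin{center}
{\LARGE\bfseries From Tracy--Widom to KPZ: Local Statistics\\[2mm] of Critical Band Matrices and of Random\\[2mm] Matrices with Dependent Entries}
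\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the extreme eigenvalues of Hermitian $n\times n$ random matrices whose entries are correlated along the diagonals over a length $L_n=O(n^{1/3})$. The Tracy--Widom law holds if $L_n=o(n^{1/3})$, and this is sharp. For $L_n\sim\gamma n^{1/3}$ the edge converges to the finite-temperature Airy process. The largest eigenvalue then follows, up to an independent Gumbel variable, the law of the KPZ equation at time $2\gamma^{-3}$. Examples include Gaussian entries and ferromagnetic XY chains. After a Fourier transform they also include the power-law band matrices at the critical exponent of the Anderson transition, whose edge crossover at bandwidth $n^{2/3}$ is thereby solved exactly. For the standard critical band matrix we show in addition that its spectrum can be coupled with that of the GUE so that all but $o(n)$ eigenvalues coincide, whenever the bandwidth tends to infinity. The Wigner--Dyson spacing law follows almost surely, with no condition on the rate of growth.
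\end{abstract}

\section{Introduction}

Wigner introduced random matrices to describe the fluctuations of energy levels. The semicircle law describes their density, and it survives both correlations between the entries and the restriction of the matrix to a band. This was shown for correlated diagonals in \cite{FL1,FL2}, for Curie--Weiss type entries in \cite{HKW}, and almost surely for band matrices with such entries by Fleermann, Kirsch and Kriecherbauer \cite{FKK}. The last paper is our starting point. We ask its questions on the scale of individual eigenvalues. How much dependence do the universal laws tolerate, what replaces them when they fail, and how fast must a bandwidth grow?

All matrices in this paper are complex Hermitian. We first consider ensembles in which entries on the same diagonal remain correlated over a distance $L_n$. Theorem~\ref{thm:edge} shows that the Tracy--Widom law persists for $L_n=o(n^{1/3})$. At the threshold it is replaced by the finite-time distribution of the Kardar--Parisi--Zhang (KPZ) equation. The hypotheses are two conditions on mixed moments, and the entries need not be Gaussian.

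For Gaussian entries, the Fourier transform turns stationary diagonals into a band matrix with independent entries. Exponentially decaying correlations become variances that decay like $|j-k|^{-2}$. This is the critical power-law band matrix of \cite{MFDQS}, a standard model for the critical point of an Anderson transition \cite{EM}. We obtain its edge crossover in closed form (Theorem~\ref{thm:band}). In the bulk, Theorem~\ref{thm:bulk} gives Wigner--Dyson statistics as soon as the bandwidth $b_n$ tends to infinity. This includes the range $b_n\ll\log n$, where the eigenvectors are predicted to be multifractal.

Edge universality for correlated entries was proved in \cite{AEKS}. There the correlations of one entry with all others are summable essentially uniformly in $n$, while here their sum may be of order $n^{1/3}$. For band matrices with a sharp cutoff, Sodin \cite{Sodin} located the edge transition at bandwidth $n^{5/6}$. Liu and Zou \cite{LZ} constructed crossover limits by diagram expansions for variances decaying like $|j-k|^{-1-\alpha}$ with $\alpha>1$. Our case is the critical one, $\alpha=1$. We are not aware that any of these earlier limit processes has been identified in closed form, but see \cite{FLD} for the density of states. Bulk universality for band matrices was established in \cite{YY,ER}, and for power-law profiles in \cite{FYY}. These works assume a bandwidth that grows like a power of $n$.

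Our main tool is the ensemble of Moshe, Neuberger and Shapiro \cite{MNS}. It is unitarily invariant, and its eigenvalues are free fermions at positive temperature. Its edge was found by Johansson \cite{Joh} in the grand canonical version and by Liechty and Wang \cite{LW} in the canonical one. The link to the KPZ equation was noticed in \cite{DLMS}. Kravtsov and Muttalib \cite{KM} observed that this ensemble is a power-law band matrix on \emph{random} sites, and argued that the sites can be replaced by a lattice if the bandwidth is large. Our contribution is to justify this replacement, at the edge and in the bulk, and to extend the edge law to a class of non-Gaussian ensembles. At the edge we use the moment method in the tradition of \cite{Sosh,Ok,Sodin}. The new point is a term-by-term comparison with the solvable ensemble, which both controls and sums the genus expansion.

The main results are stated in Section~\ref{sec:results}. Section~\ref{sec:examples} contains the examples, and Section~\ref{sec:proofs} the proofs.

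We close with a problem that we do not solve. For a \emph{fixed} bandwidth $b$ we expect the bulk statistics of the critical band matrix to be exactly those of free fermions at positive temperature. Their fugacity $z$ should be given by $-\Li_{1/2}(-z)=y:=\pi\sqrt{8b}\,\varrho$, where $\varrho$ is the density of states of the band matrix. The level compressibility would then be $1-y/\sqrt2+(2/\sqrt3-1)y^2+O(y^3)$. Both coefficients agree with the virial expansion in \cite{KYC}. The discrepancy between the two ensembles reported there disappears when they are compared at equal density of states. Real symmetric matrices and the edge for $L_n\gg n^{1/3}$ are not treated here either.

\section{Statement of Main Results}\label{sec:results}

We identify $[n]=\{1,\dots,n\}$ with $\Z/n\Z$. For an index pair $P=(i,j)$ and $m\in\Z$ we write $P^T=(j,i)$ and $P+m=(i+m,j+m)$. A \emph{Hermitian scheme} is a sequence $(a_n)_n$ of Hermitian $n\times n$ random matrices whose entries have moments of all orders. For $0<q<1$ put
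\[
c_q(P,Q):=\sum_{m\in\Z:\ Q=P^T+m}q^{|m|}.
\]
This is the covariance of a Gaussian matrix whose cyclic diagonals have exponentially decaying correlations. A list $(P_1,m_1),\dots,(P_l,m_l)$ in $[n]^2\times\Z$ is called \emph{separated} if
\begin{itemize}
\item no $P_i$ lies on the main diagonal,
\item each $P_i+m_i$ lies in $[n]^2$ without reduction modulo $n$,
\item for $i\ne j$, neither $P_j$ nor $P_j^T$ is of the form $P_i+u$ with $|u|\le\sqrt n$.
\end{itemize}

\begin{definition}\label{def:CL}
Let $1\le L_n=O(n^{1/3})$. A Hermitian scheme has \emph{correlation length} $L_n$ if the following conditions hold.
\begin{enumerate}
\item[(CL1)] Gaussian domination: There is $c\in(0,1]$ such that, with $q_0=e^{-c/L_n}$, for all $n$, $k$ and all index pairs $P_1,\dots,P_k$,
\[
|\E\, a_n(P_1)\cdots a_n(P_k)|\le\sum_{\pi}\prod_{\{i,j\}\in\pi}c_{q_0}(P_i,P_j).
\]
The sum is over the pair partitions of $[k]$.
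\item[(CL2)] Factorization: For every $K>0$, as $n\to\infty$,
\[
\E\prod_{i=1}^l a_n(P_i)\overline{a_n(P_i+m_i)}-\exp\Big(-\frac1{L_n}\sum_{i=1}^l|m_i|\Big)\longrightarrow0,
\]
uniformly over separated lists with $l\le n^{2/3}$, $\sum_i|m_i|\le KL_n$ and $\max_i|m_i|\le KL_nn^{-1/3}$.
\end{enumerate}
\end{definition}

These conditions play the roles of (AAU1) and (AAU2) in \cite{FKK}. If $L_n=o(n^{1/3})$, then (CL2) concerns only $m_i=0$ and is a normalization of the variances.

For $\gamma>0$ let $f_\gamma(u)=(1+e^{-u/\gamma})^{-1}$, and let $f_0=\one_{(0,\infty)}$. We denote by $\mathcal A_\gamma$ the determinantal point process on $\R$ with kernel
\[
\mathcal K_\gamma(x,y):=\int_\R f_\gamma(u)\Ai(x+u)\Ai(y+u)\,du .
\]
Thus $\mathcal A_0$ is the Airy process, and $\mathcal A_\gamma$ is its finite-temperature version. Let $h(\tau,x)$ be the narrow wedge solution of the KPZ equation. This means that $Y=e^h$ solves $\partial_\tau Y=\frac12\partial_x^2Y+\xi Y$ with $Y(0,\cdot)=\delta_0$ and space-time white noise $\xi$. Let $\mathcal G$ be an independent standard Gumbel variable. By \cite{ACQ} (see also \cite{BG}),
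\begin{equation}\label{eq:KPZ}
\det(1-\mathcal K_\gamma)_{L^2(x,\infty)}=\Prob\Big(\gamma\big(h(\tau,0)+\tfrac{\tau}{24}+\mathcal G\big)\le x\Big),\qquad \tau=2\gamma^{-3}.
\end{equation}
The \emph{edge process} of a matrix with eigenvalues $\lambda_1\le\dots\le\lambda_n$ is $\sum_i\delta_{n^{2/3}(\lambda_i-2)}$. Convergence of point processes is in distribution for the vague topology.

\begin{theorem}\label{thm:edge}
Let $(a_n)_n$ have correlation length $L_n$ with $L_n/n^{1/3}\to\gamma\in[0,\infty)$. Then the edge process of $X_n=a_n/\sqrt n$ converges to $\mathcal A_\gamma$. Moreover:
\begin{enumerate}
\item If $\gamma=0$, then $n^{2/3}(\lambda_n-2)$ converges to the GUE Tracy--Widom law.
\item If $\gamma>0$, then $n^{2/3}(\lambda_n-2)$ converges in distribution to $\gamma\big(h(\tau,0)+\frac\tau{24}+\mathcal G\big)$ with $\tau=2\gamma^{-3}$.
\end{enumerate}
\end{theorem}

\begin{remark}
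Because of the Gumbel summand, the upper tail in statement 2 is at least exponential. No affine rescaling turns this limit into the Tracy--Widom law, so the exponent $1/3$ is sharp.
\end{remark}

We turn to the bulk. A \emph{Gaussian matrix with variances $S_{jk}$} is a centered Hermitian Gaussian matrix with $\E H_{jk}H_{lm}=S_{jk}\delta_{jm}\delta_{kl}$. The GUE matrix $W_n$ is the case $S_{jk}=1/n$. We write
\[
\Phi_q(\theta):=\sum_{m\in\Z}q^{|m|}e^{im\theta}=\frac{1-q^2}{|1-qe^{i\theta}|^2}.
\]

\begin{definition}\label{def:band}
The \emph{critical band matrix} $H_n$ with bandwidth $b$ is the Gaussian matrix with variances
\[
S_{jk}=\sum_{l\in\Z}\frac{b}{\pi\,(b^2+(j-k+ln)^2)}=\frac1n\Phi_q\Big(\frac{2\pi(j-k)}n\Big),\qquad q=e^{-2\pi b/n}.
\]
\end{definition}

These variances are proportional to $[\sinh^2(\pi b/n)+\sin^2(\pi(j-k)/n)]^{-1}$. Up to normalization and the parametrization of the bandwidth, this is the periodic ensemble of the physics literature \cite{EM,KYC}.

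For two multisets of $n$ real numbers, let $\dist$ be the least number of points that must be moved to turn one into the other. A point that is moved counts fully, however small the displacement.

\begin{theorem}\label{thm:bulk}
Let $H_n$ be the critical band matrix with bandwidth $2\le b_n\le n$.
\begin{enumerate}
\item There is a coupling of $H_n$ and $W_n$ such that, with an absolute constant $C$,
\[
\E\dist(\spec H_n,\spec W_n)\le Cn\sqrt{\frac{\log b_n}{b_n}} .
\]
\item If $b_n\to\infty$ and the Borel functions $f_n$ are $1$-Lipschitz for $\dist$, then
\[
\frac1n\big(f_n(\spec H_n)-\E f_n(\spec W_n)\big)\to0\qquad\text{almost surely}.
\]
This holds for every joint realization of the matrices $H_n$.
\end{enumerate}
\end{theorem}

\begin{remark}
Neither statement extends to a constant bandwidth with an error $o(n)$, even after rescaling. The expected spectral moments of $H_n$ satisfy $m_4=2m_2^2+S_{11}^2$, and $S_{11}\ge1/(\pi b)$. So already the semicircle law fails.
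\end{remark}

\begin{corollary}
Let $b_n\to\infty$, $b_n\le n$, and let $F_\sigma$ be the semicircle distribution function. Almost surely, the empirical distribution of the spacings $n(F_\sigma(\lambda_{i+1})-F_\sigma(\lambda_i))$ of $H_n$ converges weakly to the Gaudin--Mehta law.
\end{corollary}
\begin{proof}
The number of spacings not exceeding $y$ is $2$-Lipschitz for $\dist$. For the GUE, its expectation divided by $n$ tends to the Gaudin--Mehta distribution function (see e.g.\ \cite{Tao}). Apply statement 2 for all rational $y$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{XY Ensembles}

We begin with ferromagnetic entries. An XY chain at inverse temperature $\beta$ is a sequence of spins $e^{i\vartheta_1},\dots,e^{i\vartheta_k}$ with density proportional to $\exp(\beta\sum_{j<k}\cos(\vartheta_{j+1}-\vartheta_j))$.

\begin{theorem}
Fill the diagonals of $a_n$ above the main diagonal with independent XY chains at inverse temperature $\beta_n\ge1$, and the main diagonal with zeros. If $2\beta_n/n^{1/3}\to\gamma\in[0,\infty)$, then the conclusions of Theorem~\ref{thm:edge} hold.
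\end{theorem}
\begin{proof}
The first spin of a chain is uniform. The increments are independent of it and of each other, with Fourier coefficients $\psi(j)=I_j(\beta_n)/I_0(\beta_n)$, where $I_j$ is the modified Bessel function. Tur\'an's inequality $I_j^2\ge I_{j-1}I_{j+1}$ gives $0\le\psi(j)\le\psi(1)^{|j|}$. Define $L_n$ by $e^{-1/L_n}=\psi(1)$. Then $L_n\ge1$ and $L_n=2\beta_n+O(1)$.

A product of spins and conjugate spins from one chain has expectation zero unless both kinds occur equally often. In that case the expectation is $\prod_e\psi(j_e)$. Here $e$ runs over the bonds, and $j_e$ is the excess of spins over conjugate spins to the left of $e$. Pair the spins with the conjugate spins in their order from left to right. The total distance of this pairing is $\sum_e|j_e|$. Hence a single pair partition already gives (CL1) with $c=1$. For the lists in (CL2) and large $n$, the segments between $P_i$ and $P_i+m_i$ use disjoint sets of bonds. The difference in (CL2) is then zero.
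\end{proof}

\subsection{Correlated Gaussian Entries and Band Matrices}

\begin{lemma}\label{lem:gauss}
Let $L_n\ge1$ and $L_n/n^{1/3}\to\gamma<\infty$. A centered Gaussian Hermitian scheme has correlation length $L_n$ if the following hold uniformly in $P$ and $Q$:
\begin{enumerate}
\item[i)] $|\E a_n(P)a_n(Q)|\le c_{q_0}(P,Q)$ with $q_0=e^{-c/L_n}$, and $\E|a_n(P)|^2=1+o(n^{-2/3})$.
\item[ii)] If $\gamma>0$, then $\E a_n(P)\overline{a_n(P+m)}=1-(|m|+o(1))/L_n$ for each fixed $m\neq0$, whenever $P+m$ needs no reduction modulo $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Wick's theorem gives (CL1). In the Wick expansion of (CL2), the partition which keeps all $l$ given pairs contributes $\exp(-\sum|m_i|/L_n)+o(1)$. At most $(2l^2)^j$ partitions break exactly $j$ of these pairs. Each of them has $j$ factors of modulus at most $3q_0^{\sqrt n/2}$, by separation, and the product of its other factors is bounded. Since $l^2q_0^{\sqrt n/2}\to0$, the sum over $j\ge1$ tends to zero.
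\end{proof}

\begin{example}
Replace the diagonals of an unnormalized GUE matrix by independent stationary Gauss--Markov sequences with the same marginals and correlations $e^{-|m|/L_n}$. Then Lemma~\ref{lem:gauss} applies.
\end{example}

\begin{theorem}\label{thm:band}
Let $f$ be an even continuous probability density whose characteristic function satisfies $|\hat f(x)|\le e^{-c|x|}$ for some $c>0$, and $\hat f(x)=1-|x|+o(x)$ as $x\to0$. Let $H_n$ be the Gaussian matrix with the periodized variances
\[
S_{jk}=\frac1{b_n}\sum_{l\in\Z}f\Big(\frac{j-k+ln}{b_n}\Big).
\]
If $n^{2/3}/(2\pi b_n)\to\gamma\in[0,\infty)$, then the conclusions of Theorem~\ref{thm:edge} hold for $H_n$. This applies in particular to the critical band matrix, for which $f$ is the Cauchy density.
\end{theorem}
\begin{proof}
Let $\mathcal F$ be the unitary Fourier matrix and put $a_n=\sqrt n\,\mathcal FH_n\mathcal F^*$. By Poisson summation, $S_{jk}=n^{-1}\sum_{m\in\Z}\hat f(2\pi b_nm/n)e^{2\pi im(j-k)/n}$. Orthogonality of characters then gives
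\[
\E a_n(P)a_n(Q)=\sum_{m:\ Q=P^T+m}\hat f(2\pi b_nm/n).
\]
So Lemma~\ref{lem:gauss} applies with $L_n=\max(1,n/(2\pi b_n))$.
\end{proof}

\section{Proof of Theorems \ref{thm:edge} and \ref{thm:bulk}}\label{sec:proofs}

For the edge we use the following form of the method of moments. For a point process $\Xi$ write $\langle\Xi,e^{tx}\rangle=\int e^{tx}\,\Xi(dx)$.

\begin{lemma}\label{lem:moments}
Let $\Xi_n$ and $\Xi_n'$ be point processes on $\R$ with $\Xi'_n\to\mathcal A_\gamma$. Suppose that for each $r$, and all $t$ in a nonempty open subset of $(0,\infty)^r$,
\[
\sup_n\E\prod_{i=1}^r\langle\Xi_n',e^{t_ix}\rangle<\infty,\qquad
\E\prod_{i=1}^r\langle\Xi_n,e^{t_ix}\rangle-\E\prod_{i=1}^r\langle\Xi'_n,e^{t_ix}\rangle\to0 .
\]
Then $\Xi_n\to\mathcal A_\gamma$, and $\Prob(\Xi_n((x,\infty))=0)\to\det(1-\mathcal K_\gamma)_{L^2(x,\infty)}$.
\end{lemma}
\begin{proof}
For both sequences, the numbers of points in compact sets have bounded moments of every order. Hence $\E(\Xi_n')^{\otimes r}\to\E\mathcal A_\gamma^{\otimes r}$ vaguely, and the measures $\E\Xi_n^{\otimes r}$ are vaguely precompact. If Laplace transforms are bounded on an open set, they converge there along every vaguely convergent sequence. So each limit point of $\E\Xi_n^{\otimes r}$ has the same Laplace transform as $\E\mathcal A_\gamma^{\otimes r}$ on an open set, and the two measures agree.

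Thus all moments of $\langle\Xi_n,g\rangle$ converge for $g\in C_c(\R)$. They determine the limit law, because the point counts of $\mathcal A_\gamma$ are sums of independent Bernoulli variables \cite{HKPV} and so have exponential moments. The last claim follows from the bound $\E\Xi_n((y,\infty))\le Ce^{-ty}$.
\end{proof}

Throughout, $q=e^{-1/L}$. Until Subsection~\ref{sec:bulk} we put $N=n^{1/3}$, take $n$ large, and assume $1\le L\le\Lambda N$ with a fixed $\Lambda$. Only the exact formulas of Lemma~\ref{lem:MNS} are needed for other values of $L$. For $t\in(0,\infty)^r$ we set
\[
s_i=t_in^{2/3},\qquad s=\sum_is_i,\qquad T(X)=\prod_{i=1}^r\tr e^{s_i(X-2)} .
\]
A statement holds \emph{for small $t$} if it holds locally uniformly on $\{t:\sum t_i<t_0\}$ for some $t_0=t_0(\Lambda)>0$. Constants may depend on $\Lambda$, $r$ and $t$, unless stated otherwise.

The first subsection describes the solvable ensemble which supplies $\Xi_n'$. The second develops the combinatorics, and the third compares the moments. The last one treats the bulk.

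\subsection{The Moshe--Neuberger--Shapiro Ensemble}

The results of this subsection are essentially known \cite{MNS,Joh,LW}. We prove them in the form that we need. For angles $\theta=(\theta_1,\dots,\theta_n)$ let $H_\theta$ be the Gaussian matrix with variances $\Phi_q(\theta_j-\theta_k)/n$, and put $p_d=\sum_je^{id\theta_j}$. Let $dU$ be Haar measure on the unitary group. Let $(U,M_n)$, with $M_n$ Hermitian, have the law proportional to
\[
\exp\Big(-\frac{n}{2(1-q^2)}\tr(M-qUMU^*)^2\Big)\,dU\,dM .
\]
Denote by $\varphi_0,\varphi_1,\dots$ the orthonormal Hermite functions for the weight $e^{-nx^2/2}$. Put
\[
\Zc_n(q)=\prod_{i=1}^n(1-q^i)^{-1},\qquad\text{so that}\qquad \Zc_n(q)\le\Zc_\infty(q)\le e^{\pi^2L/6}.
\]

\begin{lemma}\label{lem:MNS}
For all $0<q<1$ the following holds.
\begin{enumerate}
\item[i)] Given $U$ with eigenangles $\theta$, the spectrum of $M_n$ has the law of $\spec H_\theta$. The density of $U$ with respect to $dU$ is $\Zc_n(q)^{-1}\exp(\sum_{d\ge1}q^d|p_d|^2/d)$.
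\item[ii)] Choose a partition $\kappa$ with at most $n$ parts with probability $q^{|\kappa|}/\Zc_n(q)$, and put $J=\{n+\kappa_i-i:i\in[n]\}$. Then $\spec M_n$ is the mixture over $J$ of the determinantal processes with kernels $\sum_{j\in J}\varphi_j(x)\varphi_j(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In an eigenbasis of $U$ the exponent is $-\frac n2\sum_{j,k}|M_{jk}|^2/\Phi_q(\theta_j-\theta_k)$. Integration over $M$ leaves a multiple of
\[
\prod_{j,k}(1-qe^{i(\theta_j-\theta_k)})^{-1}=\exp\Big(\sum_{d\ge1}q^d|p_d|^2/d\Big).
\]
By Cauchy's identity and the orthonormality of Schur functions, its Haar integral is $\Zc_n(q)$. This proves i).

Now integrate over $U$ instead. By the Harish-Chandra--Itzykson--Zuber formula, the eigenvalue density is proportional to
\[
\det\Big[\exp\Big(-n\,\frac{(1+q^2)(\lambda_i^2+\lambda_k^2)-4q\lambda_i\lambda_k}{4(1-q^2)}\Big)\Big]_{i,k}.
\]
By Mehler's formula the entries are proportional to $\sum_jq^j\varphi_j(\lambda_i)\varphi_j(\lambda_k)$. The Cauchy--Binet formula gives ii).
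\end{proof}

The empty partition gives $J_0=\{0,\dots,n-1\}$, which is the GUE.

\begin{lemma}\label{lem:MNSedge}
For small $t$ we have $\sup_n\E T(M_n)<\infty$. If $L/N\to\gamma$, then the edge process of $M_n$ converges to $\mathcal A_\gamma$.
\end{lemma}
\begin{proof}
Give all partitions the law $q^{|\kappa|}/\Zc_\infty(q)$. The event of at most $n$ parts has probability $\Zc_n/\Zc_\infty\to1$, so conditioning on it is harmless. Let $\omega$ be an independent integer with $\Prob(\omega=j)\propto q^{j^2/2}$. We use the standard fact behind Jacobi's triple product (see e.g.\ \cite{BB}): the set $\{\kappa_i-i+\omega:i\ge1\}$ contains the integers $j$ independently, with probabilities $(1+q^{-j-1/2})^{-1}$.

\underline{Step 1: Convergence.} We have $\omega/N\to0$ in probability. By the law of large numbers,
\[
\frac1N\sum_j(\one_J(j)-\one_{J_0}(j))\,\delta_{(n-j)/N}\longrightarrow(f_\gamma(u)-f_0(u))\,du
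\]
in probability, with weak convergence of the positive and of the negative parts. With probability tending to one, only indices $j\ge n/2$ occur in this sum. For these, $|n^{-1/6}\varphi_j|\le C$ \cite[Section~8.91]{Szego}. Moreover $n^{-1/6}\varphi_j(2+xn^{-2/3})-\Ai(x+u)\to0$ locally uniformly in $x$ and $u=(n-j)/N$, and the rescaled GUE kernel tends to $\mathcal K_0$ \cite[Section~3.7]{AGZ}. So the rescaled kernel of $J$ tends to $\mathcal K_\gamma$ locally uniformly, in probability. The convergence of the edge process follows.

\underline{Step 2: Moments.} For the moment let $t>0$ be a number and $s=tn^{2/3}$. We have
\[
\int e^{sx}\varphi_j(x)^2dx=e^{s^2/2n}\sum_{l}\binom jl\frac{(s^2/n)^l}{l!},
\]
which increases with $j$. Put $a=s\sqrt{j/n}$. The inequalities $\binom jl\le\frac{j^l}{l!}e^{-l(l-1)/2j}$ and $l^2\ge2al-a^2$ bound this integral by $e^{s^2/n}I_0(2ae^{(1-2a)/4j})$. For $j\ge n/2$ the argument of $I_0$ is $2a-s^2/n+O(1)$. Since $I_0(x)\le Ce^x/\sqrt x$ and $2a-2s\le t(j-n)/N$, we obtain
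\[
\int e^{s(x-2)}\varphi_j(x)^2dx\le CN^{-1}e^{t(j-n)/N}\qquad(j\ge n/2).
\]
By monotonicity, the indices $j<n/2$ contribute $o(1)$ in total. Hence
\[
\E[\tr e^{s(M_n-2)}\mid J]\le C(1+B(t)),\qquad B(t):=\frac1N\sum_{i\ge1}e^{t(\kappa_i-i)/N}.
\]
By Hadamard's inequality, the correlation functions given $J$ are at most products of one-point functions. So it remains to bound $\E\prod_iB(t_i)$ for small $t$. Multiplying each $B(t_i)$ by $e^{t_i\omega/N}$ can only increase this expectation, because $\omega$ is symmetric and independent of $\kappa$. We can then use independence of the sites. The result is at most a finite sum of products of terms $N^{-1}\sum_{j\in\Z}\min(1,q^j)e^{uj/N}$, where $u$ is a nonempty partial sum of the $t_i$. These terms are bounded if $\sum t_i\le1/(2\Lambda)$.
\end{proof}

\subsection{Combinatorics}

A \emph{gluing} $G$ consists of $r$ rooted oriented polygons with $k_1,\dots,k_r\ge0$ sides, together with a pair partition of all sides. Identifying paired sides with opposite orientations produces a graph on an oriented surface. The graph may be disconnected, and a polygon without sides is an isolated vertex. We write $V$ and $E$ for the numbers of vertices and edges, and $\Delta$ for the maximal degree. The weight of $G$ is
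\[
w(G)=n^{V-E}\prod_{i=1}^re^{-2s_i}\frac{s_i^{k_i}}{k_i!}.
\]
We call $G$ \emph{small} if $\sum k_i\le n^{2/3}$. In that case $V\le E+r\le n^{2/3}$.

A \emph{flow} $m$ assigns an integer to each side, with opposite values on paired sides. Let $\|m\|$ be the sum of $|m|$ over the edges. Let $\dv m(v)$ be the sum of $m$ over the sides starting at the vertex $v$. The flow is \emph{closed} if $\dv m=0$. For $d\in\Z^V$ put
\[
F_q(G,d)=\sum_{m:\ \dv m=d}q^{\|m\|},\qquad F_q(G)=F_q(G,0).
\]
These are the Fourier coefficients of the positive function $\prod_{\text{edges }uv}\Phi_q(\theta_u-\theta_v)$, so $F_q(G,d)\le F_q(G)$. Consequently, if all flows with divergence $d$ have $\|m\|\ge x$, then
\begin{equation}\label{eq:source}
F_q(G,d)\le q^{x/2}F_{\sqrt q}(G).
\end{equation}
One may always take $x=\frac12\sum_v|d_v|$.

In Wick's expansion for $H_\theta$, the matrix indices become labels of the vertices. Expanding each variance in its Fourier series gives
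\begin{equation}\label{eq:wick}
\E T(H_\theta)=\sum_Gw(G)A_\theta(G),\qquad A_\theta(G):=\sum_dF_q(G,d)\prod_v\frac{p_{d_v}}n\ \ge0 .
\end{equation}
Here $A_\theta(G)\geq0$ because it is an average of products of values of $\Phi_q$. For equidistant angles $\theta_j=2\pi j/n$ we have $p_d/n=\one_{n\Z}(d)$. Then \eqref{eq:wick} becomes the first of the two sums
\[
\Sigma^{\rm per}(q):=\sum_Gw(G)\sum_{d\in n\Z^V}F_q(G,d),\qquad \Sigma(q):=\sum_Gw(G)F_q(G).
\]
Clearly $\Sigma(q)\le\Sigma^{\rm per}(q)$, and both increase with $q$. We start with a crude bound.

\begin{lemma}\label{lem:crude}
For small $t$ we have $\Sigma^{\rm per}(q)\le n^re^{Cs}$, with $C$ depending only on $\Lambda$. Gluings that are not small contribute $o(1)$ to $\Sigma^{\rm per}(q)$ and to $\E T(M_n)$. Flows that are not closed contribute $o(1)$ to $\Sigma^{\rm per}(q)$.
\end{lemma}
\begin{proof}
For equidistant angles, the variances of $H_\theta$ are at most $3L/n$ and their row sums are at most $2$. The bound of \cite{BvH} gives $\E\|H_\theta\|\le C(1+\sqrt{L\log n/n})\le C$. By Gaussian concentration, $\E e^{s\|H_\theta\|}\le\exp(Cs+Cs^2L/n)$. This is at most $e^{Cs}$ for $s\le n^{2/3}$, which proves the first claim.

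Doubling all $s_i$ multiplies $w(G)$ by $2^{\sum k_i}e^{-2s}$. So the gluings that are not small contribute at most $2^{-n^{2/3}}e^{2s}$ times the full sum at $2t$. By the first claim and Lemma~\ref{lem:MNSedge}, this is $o(1)$ in both cases if $t_0$ is small. Finally, a flow with $0\ne\dv m\in n\Z^V$ has $\|m\|\ge n$. Such flows contribute at most $q^{n/2}\Sigma^{\rm per}(\sqrt q)=o(1)$.
\end{proof}

The next lemma is the central step. It compares random sites with the lattice, separately for each gluing. Let $A(G)$ be the expectation of $A_\theta(G)$ for the law of $U$ in Lemma~\ref{lem:MNS}, so that $\E T(M_n)=\sum_Gw(G)A(G)$.

\begin{lemma}\label{lem:compare}
There are $c,C>0$, depending only on $\Lambda$, such that for all small gluings and all integers $D\ge1$,
\[
-e^{-cn^{2/3}}F_{\sqrt q}(G)\ \le\ A(G)-F_q(G)\ \le\ C\Big(\frac1D+\frac{(1+\Delta)^D}{n^{2/3}}\Big)F_{\sqrt q}(G).
\]
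\end{lemma}
\begin{proof}
Let $g_1,g_2,\dots$ be independent, centered, rotation invariant complex Gaussians with variances
\[
v_d=\frac d{1-q^d}\le d+L .
\]
Put $g_{-d}=\bar g_d$ and $g_0=n$. Define $\Gamma(G)=\sum_dF_q(G,d)\,\E\prod_v(g_{d_v}/n)$.

\underline{Step 1: Estimate of $\Gamma(G)$.} By Wick's theorem, $\Gamma(G)$ is a sum over families of $j\ge0$ disjoint pairs of vertices, and over nonzero integers $e_1,\dots,e_j$. The summand is $F_q(G,d)\prod_i(v_{|e_i|}/n^2)$, where $d=\pm e_i$ on the two vertices of the $i$-th pair and $d=0$ elsewhere. All terms are nonnegative, and $j=0$ gives $F_q(G)$.

Suppose the $2j$ vertices have mutual graph distances at least $D$. A flow with divergence $d$ decomposes, without cancellation, into cycles and $\sum|e_i|$ unit paths between these vertices. Thus \eqref{eq:source} applies with $x=D\sum|e_i|$. Now
\[
\sum_{e\ne0}(|e|+L)\,q^{D|e|/2}\le 12L^2/D ,
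\]
so the family contributes at most $(12L^2/Dn^2)^jF_{\sqrt q}(G)$. With $D=1$ this bound holds for every family.

There are at most $n^{4j/3}/(2^jj!)$ families. Those containing two vertices at distance less than $D$ number at most $(2j)^2(1+\Delta)^Dn^{-2/3}$ times this bound. As $n^{4/3}L^2/n^2\le\Lambda^2$, summation over $j\ge1$ gives
\begin{equation}\label{eq:Gamma}
0\le\Gamma(G)-F_q(G)\le C\min\Big(1,\frac1D+\frac{(1+\Delta)^D}{n^{2/3}}\Big)F_{\sqrt q}(G).
\end{equation}

\underline{Step 2: Moments of the $p_d$.} For a partition $\alpha$ with $\alpha(d)$ parts equal to $d$, put $p_\alpha=\prod p_d^{\alpha(d)}$ and $z_\alpha=\prod d^{\alpha(d)}\alpha(d)!$. We use the same product notation for other sequences. Let $|\alpha|=|\beta|$. By the Frobenius formula,
\[
\int p_\alpha\bar p_\beta\,dU=\sum_\kappa\chi^\kappa(\alpha)\chi^\kappa(\beta),
\]
summed over the partitions of $|\alpha|$ with at most $n$ parts (see \cite{DE}). By orthogonality of the characters $\chi^\kappa$, this equals $\delta_{\alpha\beta}z_\alpha$ if $|\alpha|\le n$, and its modulus never exceeds $\sqrt{z_\alpha z_\beta}$.

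The numbers $\delta_{\alpha\beta}z_\alpha$ are the moments of independent complex Gaussians $\zeta_d$ with variances $d$. Weighting their law by
\[
\exp\Big(\sum_dq^d|\zeta_d|^2/d\Big)=\sum_\rho q^{|\rho|}|\zeta_\rho|^2/z_\rho
\]
gives $\Zc_\infty(q)$ times the law of $(g_d)$. We expand the density of $U$ in the same way. The terms with $|\rho|\le n-|\alpha|$ agree, and so
\[
\big|\Zc_n(q)\,\E p_\alpha\bar p_\beta-\Zc_\infty(q)\,\E g_\alpha\bar g_\beta\big|\le2\sum_{|\rho|>n-|\alpha|}\frac{q^{|\rho|}}{z_\rho}\sqrt{z_{\alpha\cup\rho}\,z_{\beta\cup\rho}} .
\]
In this sum $q^{|\rho|}\le q^{(n-|\alpha|)/4}q_1^{|\rho|}$ with $q_1=q^{3/4}$. Let $g'_d$ be the Gaussians belonging to $q_1$. By the Cauchy--Schwarz inequality, the right side is at most
\begin{equation}\label{eq:err}
2q^{(n-|\alpha|)/4}\,\Zc_\infty(q_1)\big(\E|g'_\alpha|^2\,\E|g'_\beta|^2\big)^{1/2}.
\end{equation}

\underline{Step 3: Summing the errors.} Only $d$ with $\sum_vd_v=0$ contribute to $A(G)$. Let $\alpha$ and $\beta$ consist of the moduli of the positive and of the negative entries of $d$. Then $|\alpha|=|\beta|=\frac12\sum|d_v|$. Since $\alpha(e)!\le V^{\alpha(e)}$, the square root in \eqref{eq:err} is at most $\prod_{v:d_v\ne0}\sqrt{V(|d_v|+2L)}$. Together with \eqref{eq:source} this gives
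\begin{align*}
\Big|A(G)-\frac{\Zc_\infty(q)}{\Zc_n(q)}\Gamma(G)\Big|
&\le2q^{n/4}e^{CL}\Big(1+\frac{\sqrt V}n\sum_{e\ne0}q^{|e|/8}\sqrt{|e|+2L}\Big)^VF_{\sqrt q}(G)\\
&\le2\exp\Big(-\frac n{4L}+CL+\frac{C(VL)^{3/2}}n\Big)F_{\sqrt q}(G).
\end{align*}
The exponent is at most $-n^{2/3}/(4\Lambda)+C\sqrt n$. Also $1\le\Zc_\infty(q)/\Zc_n(q)\le1+e^{-cn^{2/3}}$. The lemma now follows from \eqref{eq:Gamma}.
\end{proof}

Next we describe the terms that carry $\Sigma(q)$. The \emph{girth} is the length of a shortest cycle, and is infinite for a forest. Call $(G,m)$ \emph{$K$-regular} if $G$ is small, $m$ is closed, and
\[
\operatorname{girth}(G)\ge N/K,\qquad\Delta\le\log^2n,\qquad\|m\|\le KL .
\]

\begin{lemma}\label{lem:regular}
For small $t$, the sum $\Sigma^{\rm per}(q)$ is bounded in $n$. For each $\varepsilon>0$ there is $K$ such that, for large $n$, the pairs $(G,m)$ which are not $K$-regular contribute at most $\varepsilon$ to it.
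\end{lemma}
\begin{proof}
By Lemma~\ref{lem:crude} we need only consider small gluings and closed flows.

\underline{Step 1: Total weight, flow and genus.} The lower bound in Lemma~\ref{lem:compare} and $A(G)\ge0$ give
\[
\Sigma(q)\le\E T(M_n)+e^{-cn^{2/3}}\Sigma(\sqrt q)+o(1).
\]
By Lemmas~\ref{lem:MNSedge} and \ref{lem:crude}, this is bounded for small $t$. We apply this bound twice more, enlarging $\Lambda$ and decreasing $t_0$. With $\sqrt q$ in place of $q$, it shows that flows with $\|m\|>KL$ contribute $O(e^{-K/2})$. Next replace $n$ by $\lfloor n/2\rfloor$, keeping $q$ and the $s_i$. This multiplies $w(G)$ by at least $2^{E-V}$ if $E\ge V$, and leaves $F_q(G)$ unchanged. Hence gluings with $E-V>K_1$ contribute $O(2^{-K_1})$. We fix a large $K_1$ and assume $E-V\le K_1$ from now on.

\underline{Step 2: Removing trees.} Consider a connected component which is not a tree. Deleting leaves repeatedly produces its \emph{core}, which is a gluing of polygons with $h_i\ge1$ sides. Closed flows vanish outside the core. In polygon $i$, mark the sides that return towards the core along a deleted edge by $-$, and all others by $+$. Cyclic matching of parentheses recovers the deleted edges from this word. So a given core arises from $\prod_i\binom{k_i}{(k_i-h_i)/2}$ gluings. Summation over $k_i$ gives the factor
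\begin{equation}\label{eq:bessel}
\sum_ke^{-2s_i}\frac{s_i^k}{k!}\binom k{(k-h_i)/2}=e^{-2s_i}I_{h_i}(2s_i)\le\frac CN\,e^{-ch_i/N}.
\end{equation}
For the inequality, shift the contour by $is_i^{-1/2}$ in the Fourier integral for $I_{h_i}$. A tree component is encoded in the same way by its Dyck word.

A core is either a cycle, or it arises from a \emph{kernel} with all degrees at least three by replacing each edge $e$ by a path of length $\ell_e$. As $E-V\le K_1$, only boundedly many kernels occur. A kernel and its lengths determine at most $\prod h_i$ rooted cores.

\underline{Step 3: Degrees.} There are at most $n^C$ choices for the cores, their degrees are bounded, and $n^{V-E}F_q(G)\le n^C$. If $\Delta>\log^2n$, then at least $j=\lfloor c\log^2n\rfloor$ subtrees are attached consecutively at some vertex. The word of one polygon then contains $j$ consecutive excursions, each beginning with $+$. Reading the word from the start of the first excursion, we see that at most $k2^{k-j}$ words of length $k$ have this property. Summation over $k$ gives $2s_i2^{-j}$ for this polygon, and at most $1$ for each other polygon. So these gluings contribute at most $n^C2^{-j}=o(1)$.

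\underline{Step 4: Girth.} The weights factor over components. By Step 1, it suffices to show that the connected gluings with a cycle shorter than $\delta N$ have small total weight when $\delta$ is small. By monotonicity we may take $L=\Lambda N$.

If the core is a cycle of length $\ell$, there are two polygons and $\ell$ rooted cores. Here $F_q=\sum_mq^{\ell|m|}\le1+2L/\ell$. By \eqref{eq:bessel} the weight is at most $CN^{-2}\sum_{\ell\le\delta N}(\ell+2L)\le C\delta$.

Now fix a kernel with $V'$ vertices and $E'$ edges. Put $y_e=\ell_e/N$ and $\eta=1/(2E')$. Then
\[
F_q(G)=\int\prod_{e=uv}\Phi_{q^{\ell_e}}(\theta_u-\theta_v)\prod_v\frac{d\theta_v}{2\pi}.
\]
For $|\theta|\le\pi$ we have
\[
\Phi_{q^{\ell_e}}(\theta)\le C\Big(1+\frac1{y_e+|\theta|}\Big)\le C(1+y_e^{\eta-1})|\theta|^{-\eta}.
\]
By H\"older's inequality, $F_q(G)$ is at most $C$ times a product with a factor $1+y_e^{-1}$ for each loop and $1+y_e^{\eta-1}$ for each other edge. The total weight of the kernel is at most
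\begin{equation}\label{eq:kernel}
CN^{3(V'-E')}\sum_{(\ell_e)}F_q(G)\prod_i\frac{h_i}Ne^{-ch_i/N},\qquad\text{where }\sum_ih_i=2\sum_e\ell_e .
\end{equation}
If some degree exceeds three, then $3(V'-E')\le-E'-1$, and \eqref{eq:kernel} is $O(N^{-1}\log^{E'}N)$. If all degrees equal three, then $3(V'-E')=-E'$. In this case the two ends of a loop are neighbors in the cyclic order at their vertex. So each loop $e$ is the whole boundary of a polygon, whose factor $h_i/N=y_e$ cancels the singularity $y_e^{-1}$. Therefore \eqref{eq:kernel} is at most
\[
C\sum_{(\ell_e)}\prod_e\frac1N(1+y_e^{\eta-1})e^{-cy_e}.
\]
The part of this sum in which some $y_e\le\delta$ is $O(\delta^\eta)$. This completes the proof.
\end{proof}

\subsection{Convergence of Expected Moments}

\begin{theorem}\label{thm:moments}
Let $(a_n)_n$ have correlation length $L=L_n$, and put $X_n=a_n/\sqrt n$. For small $t$, where $t_0$ may also depend on the constant in \textup{(CL1)},
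\[
\E T(M_n)=\Sigma(q)+o(1)\qquad\text{and}\qquad\E T(X_n)=\Sigma(q)+o(1).
\]
\end{theorem}
\begin{proof}
\underline{Step 1: The ensemble $M_n$.} By Lemma~\ref{lem:crude} we may restrict both sums to small gluings. The proof of Lemma~\ref{lem:compare} shows that $|A(G)-F_q(G)|\le CF_{\sqrt q}(G)$ for all of them, see \eqref{eq:Gamma}. By Lemma~\ref{lem:regular} for $\sqrt q$, those with $\Delta>\log^2n$ contribute $o(1)$. For the others, Lemma~\ref{lem:compare} bounds the total difference by $(C/D+o(1))\Sigma(\sqrt q)$. Let $n\to\infty$ and then $D\to\infty$.

\underline{Step 2: Expansion for $X_n$.} By (CL1), $\|X_n\|$ has all exponential moments, so we may expand the exponentials. A \emph{labeling} assigns an index in $[n]$ to each corner of polygons with $k_1,\dots,k_r$ sides. Each side $\sigma$ then carries an index pair $P_\sigma$. We have
\begin{equation}\label{eq:expand}
\E T(X_n)=\sum_{k_1,\dots,k_r}\ \prod_ie^{-2s_i}\frac{(s_i/\sqrt n)^{k_i}}{k_i!}\sum_{\text{labelings}}\E\prod_\sigma a_n(P_\sigma).
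\end{equation}
Call a labeling \emph{compatible} with $(G,m)$ if $P_{\sigma'}=P_\sigma^T+m(\sigma)$ for all paired sides $\sigma,\sigma'$. Condition (CL1) bounds the modulus of the expectation in \eqref{eq:expand} by the sum of $q_0^{\|m\|}$ over all compatible $(G,m)$.

Compatibility prescribes the differences between the labels of successive corners around each vertex $v$, and these differences add up to $\dv m(v)$. So compatible labelings exist only if $\dv m\in n\Z^V$. In that case there are exactly $n^V$ of them, with one free label for each vertex. The majorant given by (CL1) is therefore $\Sigma^{\rm per}(q_0)$.

\underline{Step 3: Most labelings are separated.} Fix $\varepsilon>0$ and apply Lemma~\ref{lem:regular} to $q_0$. After enlarging $K$ by the factor $1/c$ from (CL1), all but $\varepsilon$ of the majorant comes from $K$-regular pairs $(G,m)$. A closed flow decomposes into cycles without cancellation. Hence a regular pair satisfies
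\[
\max|m|\le\|m\|/\operatorname{girth}(G)\le K^2L/N=O(1).
\]
For each edge take its first side $\sigma$, and form the list of all $(P_\sigma,m(\sigma))$. We claim that this list is separated for all but a fraction $o(1)$ of the compatible labelings, uniformly in regular $(G,m)$.

Choose the free labels independently and uniformly. The graph has no loops or multiple edges, so each $P_\sigma$ is uniform on $[n]^2$. The first two conditions of separation fail with probability at most $(E+2\|m\|)/n$. Two edges without a common vertex violate the third with probability $O(n^{-3/2})$. Two edges with a common vertex can violate it only if their index differences agree up to sign, which has probability at most $2/n$. The total probability of failure is
\[
O\Big(\frac{E+\|m\|}n+\frac{E^2}{n^{3/2}}+\frac{E\Delta}n\Big)=o(1),
\]
as claimed.

\underline{Step 4: Conclusion.} Call a labeling \emph{good} if it is compatible with a regular pair for which the list is separated. This pair is unique. Indeed, separation and the bound on $\max|m|$ leave only one possible partner for each side, and the labels then determine $m$.

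By Step 3, the labelings that are not good contribute at most $\varepsilon+o(1)$ to \eqref{eq:expand} in absolute value. For a good labeling, (CL2) shows that the expectation is $q^{\|m\|}(1+o(1))$, uniformly, because $q^{\|m\|}\ge e^{-K}$. So the good labelings contribute
\[
(1+o(1))\sum_{(G,m)\text{ regular}}w(G)q^{\|m\|}.
\]
Since $q\le q_0$, the last sum differs from the bounded quantity $\Sigma(q)$ by at most $\varepsilon$. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
By Lemma~\ref{lem:MNSedge} and Theorem~\ref{thm:moments}, the edge processes of $X_n$ and $M_n$ satisfy the hypotheses of Lemma~\ref{lem:moments}. For $\gamma=0$ the limiting determinant is the Tracy--Widom distribution function. For $\gamma>0$ it is given by \eqref{eq:KPZ}.
\end{proof}

\subsection{Coupling with the GUE}\label{sec:bulk}

From now on $2\le b\le n$ and $L=n/(2\pi b)$, and constants are absolute. Let $\nu$, $\nu_\theta$ and $\mu$ be the laws of the spectra of $H_n$, $H_\theta$ and $M_n$. The density of $U$ in Lemma~\ref{lem:MNS} is at least $1/\Zc_n(q)$. Therefore
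\begin{equation}\label{eq:minor}
\int\nu_\theta\,dU\le e^{2L}\mu .
\end{equation}
So the random sites can be replaced by the rigid eigenangles of a Haar unitary matrix, at an entropy cost $O(n/b)$. We first show that $\mu$ is concentrated near the GUE, and then compare Haar eigenangles with the lattice.

\begin{lemma}\label{lem:conc}
If $f$ is Borel and $1$-Lipschitz for $\dist$, then for all $u\in\R$,
\[
\int e^{u(f-\E f(\spec W_n))}\,d\mu\le e^{u^2n+4L}.
\]
\end{lemma}
\begin{proof}
For a finite-dimensional subspace $Y\subset L^2(\R)$, let $\mu_Y$ be the determinantal process of the projection onto $Y$. We use the following theorem \cite{Lyons} (see also \cite{Gold}): if $Y'\subset Y$, then $\mu_{Y'}$ and $\mu_Y$ can be coupled so that the first configuration is contained in the second.

Fix $J$, and let $Y$ be spanned by the $\varphi_j$ with $j\in J$. We follow the martingale argument of \cite{PP} and reveal the $n$ points in random order. Given the first $k$ points, the others have the law $\mu_{Y_k}$, where $Y_k$ consists of the functions in $Y$ vanishing at those points \cite{HKPV}. As $Y_{k+1}$ has codimension one in $Y_k$, the coupling shows that revealing one more point changes the conditional expectation of $f$ by at most $1$. By the Azuma--Hoeffding bound,
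\[
\E\big[e^{u(f-\E[f|J])}\mid J\big]\le e^{u^2n/2}.
\]
Let $\delta=\#(J\setminus J_0)=\#\{i:\kappa_i\ge i\}$, so that $\delta^2\le|\kappa|$. Coupling the processes of $J$ and $J_0$ through that of $J\cap J_0$ gives $|\E[f|J]-\E f(\spec W_n)|\le\delta$. Finally $|u|\delta\le u^2L/2+|\kappa|/(2L)$ and $\E e^{|\kappa|/2L}\le\Zc_\infty(\sqrt q)\le e^{4L}$. Since $L\le n$, the lemma follows.
\end{proof}

Order the angles as $0\le\theta_1\le\dots\le\theta_n<2\pi$. Let $R_{jk}$ be the variance of the $(j,k)$ entry of $H_n$ divided by that of $H_\theta$. Note that $R_{jj}=1$. Put
\[
\mathcal D(\theta)=\sum_{j<k}(R_{jk}-1)^2(1+R_{jk}^{-1}).
\]

\begin{lemma}\label{lem:rigid}
We have $\int\mathcal D(\theta)\,dU\le Cn\,b^{-1}\log b$.
\end{lemma}
\begin{proof}
Put $x_k=n\theta_k/2\pi$ and extend by $x_{k+n}=x_k+n$. For $1\le l\le n/2$ let $y_{k,l}=x_{k+l}-x_k-l$. Then $R_{k,k+l}=(B'/B)^2$, where
\[
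B=\sqrt{\sinh^2\tfrac{\pi b}n+\sin^2\tfrac{\pi l}n},\qquad B'=\sqrt{\sinh^2\tfrac{\pi b}n+\sin^2\tfrac{\pi(l+y_{k,l})}n}.
\]
We have $|B'-B|\le\pi|y_{k,l}|/n$, $B\ge c(b+l)/n$ and $B,B'\ge\pi b/n$. The corresponding term of $\mathcal D$ is thus
\[
\Big(\frac{B'-B}B\Big)^2\Big[\Big(1+\frac{B'}B\Big)^2+\Big(1+\frac B{B'}\Big)^2\Big]\le C\,\frac{y_{k,l}^2+y_{k,l}^4/b^2}{(b+l)^2}.
\]
Under Haar measure, the number of $x_k$ in an interval of length $\ell$ is a sum of independent Bernoulli variables. Its mean is $\ell$ and its variance is at most $C\log(2+\ell)$ (see e.g.\ \cite{Meckes}). Let $Y_j$ be the maximum of $|y_{k,l}|$ over $x_k\in[j,j+1)$, or zero if there is no such point. If $Y_j>u\ge1$, then the count in $[j+1,j+l+u]$ or in $[j,j+1+l-u]$ deviates from its mean by at least $u$. By Bernstein's inequality,
\[
\Prob(Y_j>u)\le4\exp\Big(-\frac{cu^2}{\log(2+l)+u}\Big).
\]
The count in $[j,j+1)$ has bounded second moment. The Cauchy--Schwarz inequality now gives $\E\sum_{k=1}^n|y_{k,l}|^p\le Cn\log^{p/2}(2+l)$ for $p=2,4$. Summation over $l$ proves the lemma.
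\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
For fixed $\theta$, consider the logarithm of the density of the law of $H_n$ with respect to that of $H_\theta$. Evaluated at $H_n$, it equals
\[
\mathcal L=\sum_{j<k}\big((R_{jk}-1)e_{jk}-\log R_{jk}\big),
\]
where the $e_{jk}$ are independent standard exponential variables. Using $R-1-\log R\le(R-1)^2/R$, we get
\begin{equation}\label{eq:LL}
\E\mathcal L\le\mathcal D(\theta),\qquad\E(\mathcal L-\E\mathcal L)^4\le9\,\mathcal D(\theta)^2.
\end{equation}

\underline{Statement 1.} Relative entropy is convex and does not increase when we pass to spectra. So \eqref{eq:minor}, \eqref{eq:LL} and Lemma~\ref{lem:rigid} give
\[
\operatorname{Ent}(\nu\,|\,\mu)\le2L+\int\mathcal D(\theta)\,dU\le Cn\,b^{-1}\log b .
\]
Let $f$ be Borel and $1$-Lipschitz. The entropy inequality and Lemma~\ref{lem:conc}, with $u=\sqrt{\log b/b}$, yield
\[
\E f(\spec H_n)-\E f(\spec W_n)\le\frac{\operatorname{Ent}(\nu\,|\,\mu)+u^2n+4L}u\le Cn\sqrt{\frac{\log b}b}.
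\]
The metric $\dist$ is bounded and lower semicontinuous. Kantorovich--Rubinstein duality therefore provides a coupling of the spectra with the required bound. We extend it to the matrices by sampling each one given its spectrum.

\underline{Statement 2.} Fix $\varepsilon>0$, and let $\mathcal B$ be the set of spectra with $|f_n-\E f_n(\spec W_n)|>\varepsilon n$. Lemma~\ref{lem:conc} gives $\mu(\mathcal B)\le2e^{4L-\varepsilon^2n/4}$. By \eqref{eq:minor}, Lemma~\ref{lem:rigid} and Markov's inequality, there is a $\theta$ for which both
\[
\nu_\theta(\mathcal B)\le8e^{6L-\varepsilon^2n/4}\qquad\text{and}\qquad\mathcal D(\theta)\le Cn\,b^{-1}\log b .
\]
As $b_n\to\infty$, we have $L=o(n)$ and $\mathcal D(\theta)=o(n)$. Hence, by \eqref{eq:LL},
\[
\nu(\mathcal B)\le e^{\varepsilon^2n/8}\,\nu_\theta(\mathcal B)+\Prob(\mathcal L>\varepsilon^2n/8)=O_\varepsilon(n^{-2}).
\]
The Borel--Cantelli lemma completes the proof.
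\end{proof}

\end{document}
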